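\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cang}{\tilde{\angle}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Triangulations of Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 57Q15, 57S15}
\keywords{Alexandrov space, triangulation, extremal subset, orbifold, $4$-manifold}

\begin{abstract}
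We prove that every finite-dimensional Alexandrov space is homeomorphic to a locally finite simplicial complex, in such a way that the extremal subsets become subcomplexes. A compact space can be triangulated equivariantly with respect to any finite group of isometries. We deduce that every compact Alexandrov $4$-space is homeomorphic to a Riemannian orbifold, that a closed topological $4$-manifold carries an Alexandrov metric exactly when it is smoothable, and that in each dimension at least four some closed manifolds carry no Alexandrov metric.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a class of singular spaces can be described locally or globally. A \emph{local description} says what a small neighborhood of a point looks like. A \emph{global description} identifies the whole space with an object of a familiar kind, such as a polyhedron or an orbifold. The first does not imply the second. Topological manifolds have the simplest possible local structure, yet in every dimension at least four some closed ones cannot be triangulated (see \cite{Fr,Ma}).

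For Alexandrov spaces, that is, complete finite-dimensional length spaces with curvature bounded below, the local description goes back to Perelman \cite{P1,P2}. He showed that each point has a neighborhood homeomorphic to the cone over its space of directions. Perelman and Petrunin \cite{PP} then stratified these spaces into topological manifolds by means of extremal subsets, and Fujioka \cite{F2} proved that this stratification is locally cone-like.

Global descriptions have been available in low dimensions. Alexandrov surfaces are manifolds, possibly with boundary. Galaz-Garc\'ia and Guijarro \cite{GG} showed that a closed Alexandrov $3$-space is a manifold or the quotient of one by an involution. In dimension four, Corro, N\'u\~nez-Zimbr\'on and Zarei \cite{CNZ} proved that a closed orientable Alexandrov space with an effective isometric $T^2$-action is equivariantly homeomorphic to a Riemannian orbifold (see also \cite{Ga,HS}). In arbitrary dimension, Mitsuishi and Yamaguchi \cite{MY} constructed covers whose nerves have the homotopy type of the space. Whether the space itself is a polyhedron has remained an open problem, even in the absence of proper extremal subsets (see \cite[Section~1.2]{F2}). Our main result solves this problem.

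\begin{theorem}\label{T:main}
Every finite-dimensional Alexandrov space is homeomorphic to a locally finite simplicial complex, by a homeomorphism which takes each extremal subset onto a subcomplex.
\end{theorem}

The space may be non-compact and may have boundary. In particular, every Gromov--Hausdorff limit of Riemannian $n$-manifolds with a common lower sectional curvature bound, collapsed or not, is a polyhedron.

It has also been an open question whether every topological manifold admits an Alexandrov metric (see \cite{AT}). Kapovitch \cite{K1} pointed out that a bi-Lipschitz form of Perelman's stability theorem would give a negative answer in dimension four. Applying Theorem~\ref{T:main} to the non-triangulable manifolds mentioned above gives the following.

\begin{corollary}\label{C:none}
For every $n\geq4$ there is a closed topological $n$-manifold which is not homeomorphic to any Alexandrov space.
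\end{corollary}

The control on extremal subsets makes Theorem~\ref{T:main} applicable to transformation groups.

\begin{theorem}\label{T:group}
Let a compact Lie group $G$ act isometrically on a compact Alexandrov space $X$. Then $X/G$ has a finite triangulation such that the orbit type is constant over each open simplex. If $G$ is finite, then $X$ has a triangulation for which the action is simplicial.
\end{theorem}

By Illman's lifting theorem \cite{Il}, such a triangulation of the orbit space makes $X$ a finite $G$-CW complex. In dimension four we find that the orbifold structure obtained in \cite{CNZ} exists without any torus action.

\begin{theorem}\label{T:orbifold}
Let $X$ be a compact Alexandrov $4$-space and let $G$ be a finite, possibly trivial, group of isometries of $X$. Then $X$ is equivariantly homeomorphic to the underlying space of a compact Riemannian $4$-orbifold on which $G$ acts isometrically.
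\end{theorem}

Here the boundary of $X$ corresponds to mirrors of the orbifold. Compact Riemannian orbifolds are Alexandrov spaces, so in dimension four the two classes have the same homeomorphism types. This fails in dimension five, as the suspension of $\mathbb{C}P^2$ shows.

\begin{corollary}\label{C:smooth}
A closed topological $4$-manifold admits an Alexandrov metric if and only if it is smoothable. An action of a finite group on such a manifold preserves some Alexandrov metric if and only if it preserves some smooth structure.
\end{corollary}

The dimension is again sharp: Ge and Qian \cite{GQ} have constructed Alexandrov metrics on closed manifolds with no PL structure in every dimension $n\geq5$. Corollary~\ref{C:smooth} complements the work of Pro and Wilhelm \cite{PW}, which compares the smooth structures of Riemannian $4$-manifolds converging to a given Alexandrov $4$-space.

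To prove Theorem~\ref{T:main} we cover the space by balls, each so small that the space is almost a cone at its scale. Neighboring balls may have very different radii. We attach to the cover a weighted Voronoi decomposition and adjust the radii so that its walls are transverse, with constants depending only on the dimension. Each cell is then a cone over its boundary. We make no attempt to understand the lower-dimensional faces. Instead, we repeat the construction with much smaller balls, whose walls are automatically almost orthogonal to the previous ones. In dimension $n$, no point lies on the walls of $n+1$ successive decompositions, and the triangulation is obtained by coning $n+1$ times.

The selection of the balls follows the proof of the Besicovitch covering theorem. The idea of removing degeneracies of a Voronoi decomposition by varying weights comes from computational geometry \cite{CDEFT}. Transversality is converted into topology by a version of Perelman's fibration theorem, whose origins are described in Section~\ref{S:regular}.

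\begin{rem}
We do not claim that the triangulation is bi-Lipschitz, or that it is unique up to subdivision. Theorem~\ref{T:orbifold} concerns finite groups, so it does not contain the $T^2$-equivariance proved in \cite{CNZ}.
\end{rem}

Section~\ref{S:prelim} collects the geometric and topological background. In Section~\ref{S:regular} we prove the fibration theorem, and in Section~\ref{S:linear} we derive from it a criterion involving only comparison angles. Section~\ref{S:cover} contains the construction of the covers. Theorem~\ref{T:main} is proved in Section~\ref{S:triang}, and the remaining statements in Section~\ref{S:four}.

\section{Preliminaries}\label{S:prelim}

\subsection{Alexandrov spaces}
Our general references are \cite{BBI,BGP,Pet}. Theorem~\ref{T:main} is trivial in dimensions $0$ and $1$. Until Section~\ref{S:four}, $X$ is an Alexandrov space of dimension $n\geq2$, scaled to have curvature at least $-1$. We write $|xy|$ for the distance, $d_p=|p\,\cdot|$, and $B(p,r)$, $\bar B(p,r)$ for open and closed balls. The open sets
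\[
X_v=\{x\in X\mid \HH^n(B(x,1))>v\},\qquad v>0,
\]
cover $X$. We denote by $\Lip_xf$ the infimum of the Lipschitz constants of $f$ on neighborhoods of $x$.

For $p\neq x$, let $\Uparrow_x^p\subset\Sigma_x$ be the set of directions of shortest paths from $x$ to $p$, and let $\angle_x(p,q)$ be the least distance between $\Uparrow_x^p$ and $\Uparrow_x^q$. The symbol $\cang pxq$ denotes the \emph{Euclidean} comparison angle at $x$, and $\cang_{-1}pxq$ the hyperbolic one. Their difference is at most the area of the hyperbolic comparison triangle. We use the following standard facts.
\begin{itemize}
\item[(A1)] The angle $\angle_x(p,q)$ is at least $\cang_{-1}pxq$, and is lower semicontinuous in $(x,p,q)$.
\item[(A2)] The derivative of $d_p$ in a direction $\xi\in\Sigma_x$ is $-\cos|\xi\Uparrow_x^p|$.
\item[(A3)] The three distances between any three points of $\Sigma_x$ add up to at most $2\pi$.
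\item[(A4)] Let $f$ be the minimum of finitely many functions $d_p+\mathrm{const}$ with $p\neq x$. Its gradient $g\in T_xX$ satisfies $|g|\leq1$, $d_xf(g)=|g|^2$, and $d_xf(\xi)\leq\langle g,\xi\rangle$ for all $\xi$. The gradient curve from $x$ is $1$-Lipschitz, has initial velocity $g$, and stays in every extremal subset containing $x$ (see \cite[Sections~1, 2 and~4]{Pet}).
\end{itemize}
Extremal subsets are closed, and $X$ itself counts as one. Each of them is a union of primitive extremal subsets, and the latter form a locally finite family $\EE$ (see \cite[Section~3]{PP}).

\begin{lem}\label{L:slab}
For every $\eta>0$ there is $\tau=\tau(n,\eta)\in(0,1)$ such that, for every $(n-1)$-dimensional Alexandrov space $\Sigma$ of curvature at least $1$ and every non-empty compact $A\subset\Sigma$,
\[
\HH^{n-1}\{\xi\in\Sigma\mid \pi/2-\tau\leq|\xi A|\leq\pi/2+\tau\}<\eta.
\]
\end{lem}

\begin{proof}
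A sequence of counterexamples with $\tau\to0$ has volume at least $\eta$. It therefore subconverges without collapse to a pair $(\Sigma,A)$, and the Hausdorff measures converge weakly \cite[10.8]{BGP}. Hence $S=\{|\xi A|=\pi/2\}$ has positive measure. Given $\xi\in S$ and a small $t$, let $\xi_t$ be the point at distance $t$ from $\xi$ on a shortest path to $A$. The ball $B(\xi_t,t)\subset B(\xi,2t)$ misses $S$. Since the measure is doubling, $S$ has no density point, a contradiction.
\end{proof}

\begin{definition}
A point $p$ is a \emph{$\delta$-vertex for $x\neq p$} if
\begin{itemize}
\item[(V1)] there is $q\neq x$ with $\angle_x(p,q)>\pi-\delta$;
\item[(V2)] whenever $0<|xy|\leq|xp|$, $\xi\in\,\Uparrow_x^p$ and $\zeta\in\,\Uparrow_x^y$, the angles $|\xi\zeta|$ and $\cang pxy$ differ by less than $\delta$.
\end{itemize}
\end{definition}

\begin{lem}\label{L:vertex}
For every $\delta>0$, each $p\in X$ is a $\delta$-vertex for all $x\neq p$ sufficiently close to $p$.
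\end{lem}

\begin{proof}
Consider a sequence of pairs $x,y$ with $x\to p$ and $0<|xy|\leq|xp|$. After rescaling by $1/|xp|$, they subconverge to points $\bar x,\bar y\in T_pX$. Choose points $q$ converging to $2\bar x$. Then $\cang pxq\to\pi$, which gives (V1). By (A1) and (A3),
\[
\cang pxy-o(1)\leq|\xi\zeta|\leq\pi-\cang qxy+o(1).
\]
It remains to see that $\cang pxy+\cang qxy\geq\pi-o(1)$. If $\bar y\neq\bar x$, this holds because the vertex of the cone, $\bar x$, $2\bar x$ and $\bar y$ embed isometrically in the plane. If $\bar y=\bar x$, then also $\cang pyq\to\pi$, so $\cang pyx+\cang qyx\leq\pi+o(1)$. The comparison angles of the triangles $pxy$ and $qxy$ at $p$ and $q$ tend to zero, and summing the angles of both triangles gives the claim.
\end{proof}

\subsection{Marked spaces and submersions}
A \emph{marked space} is a locally compact metrizable space with a locally finite indexed family of closed subsets, its \emph{marks}. Homeomorphisms of marked spaces are always required to match marks with the same index. Subspaces and products inherit marks. Unless stated otherwise, $X$ is marked by $\EE$ and Euclidean spaces have no marks.

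A \emph{cone} over a compact marked space $L$ is the space $L\times[0,1]/L\times\{0\}$, with a marking which extends that of $L=L\times\{1\}$ and in which each non-empty mark is the subcone over its intersection with $L$. The cone over the empty set is the vertex. Removing $L$ gives an \emph{open cone}.

We adapt Perelman's notion of an MCS space. The empty space has depth $0$. A marked space has depth at most $d+1$ if each point is the vertex of an open neighborhood which is an open cone over a compact marked space of depth at most $d$. A marked space of finite depth is an \emph{MCS space}. Finite-dimensional polyhedra marked by subpolyhedra are examples. Open subsets and products of MCS spaces are MCS, and so are open cones over compact ones. For products this follows by induction on depth, since a product of cones is the cone over the join.

A continuous map $f\colon Y\to B$ from a marked space is a \emph{submersion at $y$} if an open neighborhood of $y$ is homeomorphic to a product $O\times Z$, with $O$ open in $B$ and $Z$ an MCS space, so that $f$ becomes the projection to $O$. This is an open condition on $y$, and it persists on restricting $f$ over a subset of $B$. If $(f,g)\colon Y\to\RR^k\times\RR^l$ is a submersion at $y$, then so is $f$.

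\begin{thm}[Siebenmann]\label{T:Sieb}
Let $B$ be a cube or an interval and let $f\colon Y\to B$ be a proper submersion. Then $f$ is trivial: for $b\in B$ there is a homeomorphism of marked spaces $Y\cong B\times f^{-1}(b)$ over $B$.
\end{thm}

\begin{proof}
Siebenmann proves that a proper submersion whose fibers are CS sets, and whose product charts respect the strata, has local trivializations respecting the strata \cite[2.3, 4.3, 6.9, 6.10, 6.14]{Si}; compare \cite[Section~9]{K2}. Recall that in a CS set each point of the $l$-dimensional stratum has a stratified neighborhood $\RR^l\times cL$, where $cL$ is the open cone over a compact stratified set, not itself required to be CS.

To apply this, let the rank of a point in a fiber be the largest $l$ for which it is the origin of a neighborhood $\RR^l\times cL$ in that fiber, with $L$ a compact MCS space. In such a neighborhood the rank is invariant under translations of $\RR^l$ and dilations of the cone. It equals $l$ on the axis and exceeds $l$ elsewhere, because $L$ is MCS. Thus the rank induces a stratification of $L$ and makes each fiber a CS set. Product charts preserve the rank. Membership in a mark is locally constant on each set of constant rank in $Y$, so a trivialization over a connected set which preserves the rank also preserves the marks. Hence $f$ is locally trivial, and therefore trivial over $B$.
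\end{proof}

\subsection{Families of cones}
The next lemma uses the method of Dyer and Hamstrom \cite{DH}. It rests on the following case of Michael's selection theorem \cite[Theorem~1.2]{Mi}. Let $\MM$ be completely metrizable and let $\MM_t$, for $t$ in a cube $B$, be a lower semicontinuous family of non-empty closed subsets. Suppose that every neighborhood $U$ of a point of $\MM$ contains a neighborhood $U'$ of that point such that each $U'\cap\MM_t$ is contractible in $U\cap\MM_t$. Then near each point of $B$ there is a continuous selection $t\mapsto h_t\in\MM_t$.

\begin{lem}\label{L:cones}
Let $K$ be a compact marked metric space, $L\subset K$ a closed subset, and $f\colon K\to B$ a continuous map to a closed cube. Write $K_t=f^{-1}(t)$ and $L_t=L\cap K_t$. Assume the following.
\begin{enumerate}
\item[(a)] The map $f|_L$ has a trivialization $\ell_t\colon L_*\to L_t$.
\item[(b)] There is a cone $C$ over $L_*$ such that each $\ell_t$ extends to a homeomorphism $C\to K_t$.
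\item[(c)] Given $s\in B$ and $\eta>0$, for all $t$ near $s$ there is a homeomorphism $(K_s,L_s)\to(K_t,L_t)$ moving points by less than $\eta$.
\end{enumerate}
Then $\ell$ extends, locally over $B$, to a trivialization of $f$ with fiber $C$.
\end{lem}

\begin{proof}
Let $\MM_t$ be the set of all extensions as in (b), and give $\MM=\bigcup_t\MM_t$ the uniform topology. By (c), $K_t$ and its marks vary continuously in the Hausdorff metric. Hence the continuous maps $C\to K$ which, for some $t$, extend $\ell_t$ and send $C$ and its marks onto $K_t$ and its marks form a closed set. Injectivity is a $G_\delta$ condition, so $\MM$ is completely metrizable. Each $\MM_t$ is closed in $\MM$ and non-empty.

Let $h\in\MM_s$ and let $g$ be as in (c). Then $u=\ell_s^{-1}g^{-1}\ell_t$ is close to the identity of $L_*$. If $\bar u$ is its conical extension, then $gh\bar u\in\MM_t$ is close to $h$. This proves lower semicontinuity.

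Fix $h_0\in\MM$. If $h,h'\in\MM_t$ are close to $h_0$, then $g=h^{-1}h'$ is close to the identity of $C$, by the uniform continuity of $h_0^{-1}$. It fixes $L_*$ pointwise. Let $g_\tau$ be the rescaled copy of $g$ on the subcone of radius $\tau\in[0,1]$, extended by the identity. This Alexander isotopy preserves the marks, depends continuously on $g$, and stays close to the identity. Thus $h'\mapsto hg_\tau$ contracts the part of $\MM_t$ near $h_0$ to $h$, inside a prescribed neighborhood of $h_0$. Michael's theorem now gives a continuous selection over a small closed cube. The resulting continuous bijection $(t,y)\mapsto h_t(y)$ of compact spaces is the required trivialization.
\end{proof}

\section{Local structure of regular maps}\label{S:regular}

The walls of our decompositions are defined by differences of functions of distance. We therefore need a fibration theorem which tolerates perturbations with small Lipschitz constant. Without extremal subsets such a theorem is due to Fujioka \cite[Theorem~5.2]{F1}, extending \cite{P1}. For Perelman's admissible maps, the version with extremal subsets is due to Kapovitch \cite[Section~9]{K2}. We need both features, so we include a proof. Lemmas~\ref{L:open} and~\ref{L:average} are versions of arguments in \cite{P1,PP}. Lemma~\ref{L:cones} replaces Perelman's construction of a continuous family of cone points.

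\begin{definition}
Let $0<\eps\leq1/2$. A map $F=(F_1,\dots,F_k)$ defined near $x\in X$ is \emph{$(\eps,\delta)$-regular at $x$} if there are points $a_0,\dots,a_k\neq x$ such that, for all $1\leq i,j\leq k$,
\begin{itemize}
\item[(R1)] $\Lip_x(F_i-d_{a_i})<\delta$;
\item[(R2)] $\angle_x(a_i,a_j)>\pi/2-\delta$ if $i\neq j$;
\item[(R3)] $\angle_x(a_0,a_i)>\pi/2+\eps$.
\end{itemize}
\end{definition}

By (A1), these conditions persist near $x$ with the same points $a_i$.

\begin{thm}\label{T:fib}
For all $n,v,\eps$ there is $\delta>0$ such that a map which is $(\eps,\delta)$-regular at $p\in X_v$ is a submersion at $p$.
\end{thm}

\begin{lem}\label{L:open}
Let $F\colon U\to\RR^k$ be $(\eps,\delta)$-regular on an open set $U\neq\emptyset$, with $16k\delta\leq\sin^3\eps$. Then $F|_{E\cap U}$ is an open map for every extremal subset $E$. In particular, $k\leq n$.
\end{lem}

\begin{proof}
Put $\lambda=\sin\eps$ and $c=\lambda^3/16$. We claim that for $y\in E\cap U$ and a unit vector $u\in\RR^k$ there is a $1$-Lipschitz curve in $E$, starting at $y$, along which $u\cdot F$ has initial lower derivative at least $2c$. Let $I=\{i\mid u_i>0\}$ and $S=\sum_{i\in I}u_i$, and choose $\xi_i\in\,\Uparrow_y^{a_i}$. If $g$ is the gradient of a function $f$ as in (A4), then
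\begin{equation}\label{E:grad}
d_yd_{a_i}(g)\leq-\langle g,\xi_i\rangle\leq-d_yf(\xi_i).
\end{equation}

If $S\leq\lambda/4$, take $f=d_{a_0}$. By \eqref{E:grad} and (R3), $d_yd_{a_i}(g)\leq-\lambda$ for all $i\geq1$. Hence $\sum u_i\,d_yd_{a_i}(g)\geq\lambda(1-S)-S\geq\lambda/2$.

If $S>\lambda/4$, take $f=\min_{i\in I}(d_{a_i}-|a_iy|)$. Then $|g|\geq d_yf(\xi_0)\geq\lambda$, so $d_yd_{a_i}(g)\geq d_yf(g)\geq\lambda^2$ for $i\in I$. For the other $i\geq1$, \eqref{E:grad} and (R2) give $d_yd_{a_i}(g)\leq\delta$. Hence $\sum u_i\,d_yd_{a_i}(g)\geq\lambda^3/4-k\delta$.

In both cases, passing from the $d_{a_i}$ to the $F_i$ costs at most $k\delta$, and the gradient curve proves the claim.

Now let $x\in E$, $\bar B(x,r)\subset U$ and $|t-F(x)|<cr$. The minimum of $|F-t|+c\,d_x$ on $E\cap\bar B(x,r)$ is attained at some $y\in B(x,r)$. If $F(y)\neq t$, the claim with $u$ pointing from $F(y)$ to $t$ contradicts minimality. So $F|_{E\cap U}$ is open. Finally, a locally Lipschitz map cannot raise Hausdorff dimension, whence $k\leq n$.
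\end{proof}

\begin{lem}\label{L:average}
There is $\eps'=\eps'(n,v,\eps)>0$ with the following property. If $F$ is $(\eps,\delta)$-regular at $p\in X_v$, with $\delta\leq1/2$, then there are a neighborhood $V$ of $p$ and a continuous function $\sigma\colon V\to\RR$ such that $(F,d_z)$ is $(\eps',2\delta)$-regular at $y$, with $a_{k+1}=z$, whenever
\[
y,z\in V,\qquad y\neq z,\qquad F(y)=F(z),\qquad\sigma(y)\leq\sigma(z).
\]
\end{lem}

\begin{proof}
For small $R<1$ let $b$ be the point at distance $R/2$ from $p$ on a shortest path to $a_0$, and put $W=\bar B(b,\eps R/20)$. By (A2) and (R3), $|a_iw|-|a_ip|\geq\frac34\eps|pw|$ for $w\in W$ and $i\geq1$. We can therefore fix $R$ so small that $\cang_{-1}a_ipw>\pi/2+\eps/2$ on $W$. For $y$ in a small ball $V$ about $p$ we then have $W\subset B(y,R)$ and
\begin{equation}\label{E:W}
\angle_y(a_i,w)>\pi/2+\eps/2\qquad(w\in W,\ i\geq1).
\end{equation}
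By volume comparison, $\HH^n(W)\geq c(n,v,\eps)R^n$. Let $\sigma(y)$ be the mean value of $d_y$ over $W$.

Let $y\neq z$ be points of $V$ with $F(y)=F(z)$. If $V$ is small, (R1) gives $\big||a_iy|-|a_iz|\big|\leq\delta|yz|$, and hence $\angle_y(a_i,z)>\pi/2-2\delta$. Put $\theta(w)=\angle_y(z,w)$. In view of \eqref{E:W}, it suffices to find $\eps'\leq\eps/2$ such that $\theta\leq\pi/2+\eps'$ on $W$ implies $\sigma(z)<\sigma(y)$. Indeed, any $w$ with $\theta(w)>\pi/2+\eps'$ can serve as the new point $a_0$.

For each $w\in W$ choose a shortest path from $y$ whose direction realizes $\theta(w)$. This defines a logarithm $W\to T_yX$ which, by hinge comparison, contracts distances by at most a factor $2$. Lemma~\ref{L:slab} with $A=\,\Uparrow_y^z$ thus gives $\tau=\tau(n,v,\eps)$ such that the set where $|\theta-\pi/2|\leq\tau$ has at most half the measure of $W$. Put $\eps'=\min\{\eps/2,\frac18\sin\tau\}$. If $\theta\leq\pi/2+\eps'$ on $W$, then $\theta<\pi/2-\tau$ on at least half of $W$. For small $V$, hinge comparison also gives
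\[
|zw|-|yw|\leq(\eps'-\cos\theta(w))\,|yz|\qquad(w\in W).
\]
Averaging, we obtain $\sigma(z)-\sigma(y)\leq(2\eps'-\frac12\sin\tau)|yz|<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fib}]
We use downward induction on the number $k$ of components, for all $\eps$ simultaneously. By Lemma~\ref{L:open}, for small $\delta$ there are no regular maps with $n+1$ or more components. Let $F$ have $k$ components. Take $\delta$ so small that Lemma~\ref{L:open} applies to $F$, and that $(\eps',2\delta)$-regular maps to $\RR^{k+1}$ are submersions on $X_v$. Let $V\subset X_v$ and $\sigma$ be given by Lemma~\ref{L:average}, with $V$ open and $F$ regular on $V$.

Call $q\in V$ a \emph{peak} if it is a strict local maximum of $\sigma$ on $F^{-1}(F(q))$. If $q$ is not a peak, then $(F,d_z)$ is a submersion at $q$ for some $z$, and so is $F$. We may thus assume that $p$ is a peak.

\step{Step 1: the fibers near a peak are cones.} Let $q$ be any peak. Take any $r>0$ so small that $\bar B(q,r)$ lies in $V$, meets only marks containing $q$, and contains no other point $y$ of the fiber through $q$ with $\sigma(y)\geq\sigma(q)$. Require also that $q$ be a $\delta/4$-vertex for all other points of this ball. Set
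\[
K_t=F^{-1}(t)\cap\bar B(q,r),\qquad L_t=K_t\cap\{d_q=r\}.
\]
We claim that the following hold for $t$ near $F(q)$.
\begin{enumerate}
\item[(i)] The map $(F,d_q)$ is a submersion at the points of $L_t$.
\item[(ii)] The space $K_t$ is a cone over $L_t$, whose vertex $z_t$ lies in exactly the same marks as $q$.
\item[(iii)] The map $F$ is a submersion at the points of $K_t\setminus\{z_t\}$.
\end{enumerate}

By Lemma~\ref{L:open}, $K_t$ contains points tending to $q$ as $t\to F(q)$. Let $z_t$ be any maximum point of $\sigma$ on $K_t$. By the choice of $r$, $z_t\to q$. By Lemma~\ref{L:average}, $(F,d_{z_t})$ is $(\eps',2\delta)$-regular on $K_t\setminus\{z_t\}$, which gives (iii). Taking $t=F(q)$ and using compactness, we see that $(F,d_q)$ is $(\eps',2\delta)$-regular on $K_t\cap T$ for all $t$ near $F(q)$, where $T=\{r/3\leq d_q\leq r\}$. This gives (i).

Let $\chi\colon\RR\to[0,1]$ be Lipschitz, equal to $0$ below $r/3$ and to $1$ above $2r/3$, and put
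\[
u_t=d_q+(1-\chi\circ d_q)(d_{z_t}-d_q).
\]
For $z_t$ close to $q$ and $y$ in a neighborhood of $T$, any directions from $y$ to $q$ and to $z_t$ are within $\delta/2$ of each other. This follows from (V1), (A1), (A3) and the compactness of $T$. Hence, on $T$,
\[
\Lip_y(u_t-d_q)\leq\delta/2+\Lip(\chi)\,|qz_t|<2\delta.
\]
Since $u_t=d_{z_t}$ on $B(q,r/3)$, the map $(F,u_t)$ is $(\eps',2\delta)$-regular on all of $K_t\setminus\{z_t\}$. Moreover, $u_t=d_q$ near $L_t$. It follows that $u_t\colon K_t\setminus\{z_t\}\to(0,r]$ is a proper submersion with $u_t^{-1}(r)=L_t$. By Theorem~\ref{T:Sieb} it is trivial, so $K_t$ is a cone with vertex $z_t$. A mark containing $q$ meets $K_t$ by Lemma~\ref{L:open}. Being closed, and a product away from $z_t$, it contains $z_t$. This proves (ii).

\step{Step 2: the cones form a bundle.} Apply Step~1 to $q=p$. Let $B$ be a small closed cube centered at $F(p)$, and let $K$ and $L$ be the unions of the $K_t$ and of the $L_t$ over $B$. Condition (a) of Lemma~\ref{L:cones} follows from (i) and Theorem~\ref{T:Sieb}, and condition (b) follows from (ii).

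To check (c), fix $s\in B$ and $\eta>0$, and regard $L$ as an additional mark. By (i) and (iii), $F|_K\colon K\to B$ is a submersion along $K_s\setminus\{z_s\}$. If $z_s$ is not a peak, it is a submersion at $z_s$ too. Then it is trivial near $s$, and (c) follows. If $z_s$ is a peak, apply Step~1 to $q=z_s$ with a radius $r'<\eta/3$ such that $\bar B(z_s,r')\subset B(p,r)$. Add the sphere $\{d_{z_s}=r'\}$ to the marks. The restriction of $F$ to $K\setminus B(z_s,r')$ is a submersion along its fiber over $s$, so it is trivial near $s$. This gives homeomorphisms
\[
K_s\setminus B(z_s,r')\to K_t\setminus B(z_s,r')
\]
which tend to the identity as $t\to s$. By (ii) they extend conically over $\bar B(z_s,r')$, where points move by at most $2r'$. This proves (c).

By Lemma~\ref{L:cones}, a neighborhood of $p$ is, over $\RR^k$, the product of an open set and an open cone over $L_{F(p)}$. The latter space is compact and MCS by (i). Hence $F$ is a submersion at $p$.
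\end{proof}

\section{Local structure of almost linear maps}\label{S:linear}

Let $p_1,\dots,p_N$ be $\delta$-vertices for a point $x$. Let $e_1,\dots,e_N$ be the standard basis of $\RR^N$ and $|\cdot|$ the standard norm. The symmetric bilinear form
\[
\langle e_\alpha,e_\beta\rangle_x=\cos\cang p_\alpha xp_\beta
\]
will serve as a substitute for the scalar product of the gradients of the $d_{p_\alpha}$. We call $c\in\RR^N$ a \emph{formal differential} of a function $f$ at $x$ if $\Lip_x(f-\sum c_\alpha d_{p_\alpha})=0$. If $f=\Phi(d_{p_1},\dots,d_{p_N})$ with $\Phi$ smooth, then $Df=\sum\partial_\alpha\Phi\,e_\alpha$ is a formal differential.

\begin{prop}\label{P:criterion}
Let $C\geq1$ and $N\leq C$.
\begin{enumerate}
\item There is a function $\omega$, depending only on $n$ and $C$, with $\omega(\delta)\to0$ as $\delta\to0$, such that
\[
\langle c,e_\alpha\rangle_x^2\leq\langle c,c\rangle_x+\omega(\delta)|c|^2\qquad\text{for all $c\in\RR^N$ and all $\alpha$.}
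\]
\item Let $x\in X_v$ and let $\delta$ be sufficiently small in terms of $n,C,v$. Suppose that $f_1,\dots,f_k$, where $k\geq1$, have formal differentials $c_1,\dots,c_k$ with $|c_i|\leq C$, and that all eigenvalues of the Gram matrix $(\langle c_i,c_j\rangle_x)$ are at least $1/C$. Then $k\leq n$, and $(f_1,\dots,f_k)$ is a submersion at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a bounded number of directions $\xi_\alpha$ at some point, each at distance greater than $\pi-\delta$ from some other direction. Along any sequence of such configurations with $\delta\to0$, the tangent cones subconverge to a cone of non-negative curvature and dimension at most $n$. The limits of the $\xi_\alpha$ lie on lines through its vertex. By the splitting theorem they lie in a Euclidean factor $\RR^l$, with $l\leq n$. The Cauchy--Schwarz inequality in this factor shows that, uniformly over all directions $\zeta$ and all $c$,
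\begin{equation}\label{E:CS}
\Big(\sum_\alpha c_\alpha\cos|\xi_\alpha\zeta|\Big)^2\leq\sum_{\alpha,\beta}c_\alpha c_\beta\cos|\xi_\alpha\xi_\beta|+o(1)|c|^2.
\end{equation}
Now take $\xi_\alpha\in\,\Uparrow_x^{p_\alpha}$. By (V2), applied to the more distant of $p_\alpha$ and $p_\beta$, the numbers $\cos|\xi_\alpha\xi_\beta|$ and $\langle e_\alpha,e_\beta\rangle_x$ differ by less than $\delta$. This gives (1).

For (2), take a sequence of counterexamples with $\delta\to0$ and with $N$ and $k\leq N$ fixed. After linear changes of the target with bounded coefficients, the Gram matrices are the identity. Pass to a limit as above, with the $c_i$ converging. The limit vectors $u_i=\sum_\alpha c_{i\alpha}\xi_\alpha\in\RR^l$ are orthonormal, so $k\leq n$. Put $u_0=-(u_1+\dots+u_k)/\sqrt k$. Choose points $a_i$ and $b_i$, joined to $x$ by unique shortest paths whose directions converge to $u_i$ and $-u_i$. Then (R3) holds with $\eps=1/(2n)$, and (R2) holds with error $o(1)$.

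To verify (R1), fix $i\geq1$. Append $p_{N+1}=a_i$ to the list of points, and append the coordinate $-1$ to $c_i$, obtaining a vector $c$. Each $p_\alpha$ has a companion $q_\alpha$ with $\angle_x(p_\alpha,q_\alpha)\to\pi$, where $q_{N+1}=b_i$. By the choice of $a_i$,
\begin{equation}\label{E:null}
\sum_{\alpha,\beta}c_\alpha c_\beta\cos\angle_x(p_\alpha,p_\beta)\to0.
\end{equation}
Let $y$ range over a sufficiently small neighborhood of $x$, depending on the term of the sequence. By (A1), $\angle_y\geq\angle_x-o(1)$ on every pair of the points $p_\alpha,q_\beta$. By (A3) and the triangle inequality, the sets $\Uparrow_y^{p_\alpha}$ and $\Uparrow_y^{q_\alpha}$ have diameter $o(1)$, and
\[
\angle_y(p_\alpha,p_\beta)+\angle_y(q_\alpha,p_\beta)=\pi+o(1).
\]
The same holds at $x$, so $\angle_y(p_\alpha,p_\beta)=\angle_x(p_\alpha,p_\beta)+o(1)$. Now \eqref{E:CS}, \eqref{E:null} and (A2) show that all directional derivatives of $\sum c_\alpha d_{p_\alpha}$ are uniformly $o(1)$ near $x$. Thus $\Lip_x(f_i-d_{a_i})\to0$. Theorem~\ref{T:fib} applies to all late terms of the sequence, a contradiction.
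\end{proof}

\section{Construction of transverse covers}\label{S:cover}

To a ball $B_i=B(p_i,r_i)$ we associate the function
\[
w_i=\frac{d_{p_i}^2-r_i^2}{2r_i},\qquad\text{so that}\qquad Dw_i=\frac{d_{p_i}}{r_i}\,e_i.
\]
The \emph{cells} of a locally finite cover $\{B_i\}$ of $X$, and their \emph{boundaries}, are
\[
P_i=\{x\mid w_i(x)\leq w_j(x)\text{ for all }j\},\qquad\partial P_i=P_i\cap\bigcup_{j\neq i}P_j.
\]
The cells are compact, they cover $X$, and $P_i\subset B_i$.

\begin{prop}\label{P:cover}
There are constants $N,c,\delta_1>0$, depending only on $n$, with the following property. Let $\rho\colon X\to(0,1/100]$ be any function such that each $p$ is a $\delta_1$-vertex for all other points of $B(p,\rho(p))$. Then $X$ has a locally finite cover of multiplicity at most $N$ by balls $B(p_i,r_i)$, with $r_i\leq\rho(p_i)$, such that:
\begin{enumerate}
\item $p_i\in P_i\setminus\partial P_i$;
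\item if $x\in P_i\cap P_j$ and $i\neq j$, then $\langle Dw_i,Dw_i-Dw_j\rangle_x\geq2/5$;
\item if $x\in\bigcap_{i\in I}P_i$ with $|I|\geq2$, and $\sum_{i\in I}\mu_i=0$, then $\big\langle\sum\mu_iDw_i,\sum\mu_iDw_i\big\rangle_x\geq c|\mu|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1: selecting the balls.} Let $R$ run through $\frac12,\frac14,\frac18,\dots$. At stage $R$, repeatedly choose a point $p$ with $\rho(p)\geq2R$ which lies in none of the balls chosen so far, and add a ball $B(p,sR)$ with $s\in[1,1.1]$. The value of $s$ will be specified in Step~4; Steps 1--3 hold for any choice. The centers are $R$-separated, so the available points of a bounded set are exhausted after finitely many choices. We treat an increasing sequence of bounded sets covering $X$ in turn, and then pass to the next stage. By construction,
\begin{equation}\label{E:order}
|p_ip_j|\geq r_i\quad\text{and}\quad r_j\leq1.1\,r_i\qquad\text{if $B_i$ was chosen before $B_j$.}
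\end{equation}
Each $x$ is covered by the end of the first stage with $2R\leq\rho(x)$. If $B(x,2\eta)\subset B_i$, then later balls of radius less than $\eta$ miss $B(x,\eta)$. All other balls belong to finitely many stages, each with separated centers. So the cover is locally finite.

\step{Step 2: counting neighbors.} We show that, when $p$ is chosen at stage $R$, fewer than $N=N(n)$ earlier balls meet $B(p,2R)$. This also bounds the multiplicity. Such a ball satisfies $r_j\leq|pp_j|\leq r_j+2R$. Those with $r_j\leq20R$ have $R$-separated centers in $\bar B(p,22R)$, so volume comparison bounds their number. Suppose that $r_i,r_j>20R$, with $B_i$ chosen first, and put $a=|pp_i|$ and $b=|pp_j|$. By \eqref{E:order}, $b\leq1.21a$ and $|p_ip_j|\geq a-2R\geq a-b/10$. Thus
\[
\cos\cang p_ipp_j\leq\frac b{2a}+\frac1{10}<\cos\frac\pi4.
\]
As $a,b<1/50$, it follows that $\angle_p(p_i,p_j)>1/2$. The size of a $1/2$-separated subset of $\Sigma_p$ is bounded in terms of $n$.

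\step{Step 3: pairs of balls.} Put
\[
A_{ij}=\frac{r_i^2+r_j^2-|p_ip_j|^2}{2r_ir_j}.
\]
Then $A_{ii}=1$, and $A_{ij}\geq-1$ if the balls meet. For $x\neq p_i,p_j$ the law of cosines gives
\begin{equation}\label{E:gram}
\langle Dw_i,Dw_j\rangle_x=\frac{|xp_i|^2+|xp_j|^2-|p_ip_j|^2}{2r_ir_j}=A_{ij}+\frac{w_i(x)}{r_j}+\frac{w_j(x)}{r_i}.
\end{equation}
For $i\neq j$, let $\gamma\leq1$ be the ratio of the smaller radius to the larger. Then
\begin{equation}\label{E:Aij}
A_{ij}\leq\gamma/2+1/10.
\end{equation}
Indeed, by \eqref{E:order}, $A_{ij}\leq\gamma/2$ if the earlier ball is the larger. Otherwise $A_{ij}\leq0.55$ and $\gamma\geq1/1.1$. Consequently
\[
w_j(p_i)=r_i\Big(\frac{r_i}{2r_j}-A_{ij}\Big)\geq-\frac{r_i}{10}>w_i(p_i),
\]
which proves (1). It also shows that $w_i\neq w_j$ at $p_i$ and at $p_j$. If $w_i(x)=w_j(x)=-t<0$, then $2t\leq\min\{r_i,r_j\}$, and
\[
\langle Dw_i,Dw_i-Dw_j\rangle_x=1-A_{ij}-t\Big(\frac1{r_i}-\frac1{r_j}\Big)\geq1-\frac\gamma2-\frac1{10}-\frac{1-\gamma}2=\frac25.
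\]
This proves (2).

\step{Step 4: choosing the radii.} Call a set $I$ of at least two indices \emph{incident} if the $w_i$, $i\in I$, take a common negative value at some point $x$. Then $|I|\leq N$, and each $p_i$, $i\in I$, is a $\delta_1$-vertex for $x$. By \eqref{E:gram},
\begin{equation}\label{E:sumzero}
\Big\langle\sum\mu_iDw_i,\sum\mu_iDw_i\Big\rangle_x=\mu^TA\mu\qquad\text{if }\mu\in\RR^I,\ \sum\mu_i=0.
\end{equation}
To obtain (3), we find positive constants $c_2,\dots,c_N$ depending only on $n$, and choose the radii so that every incident $I$ satisfies
\begin{equation}\label{E:goal}
\mu^TA\mu\geq c_{|I|}|\mu|^2\qquad\text{if }\mu\in\RR^I,\ \sum\mu_i=0.
\end{equation}
By \eqref{E:Aij} we can take $c_2=2/5$.

Suppose that \eqref{E:goal} holds for the balls already chosen, and that we are adding $B_m=B(p,sR)$. Let $J$ be a set of $k\geq2$ earlier indices such that $J\cup\{m\}$ is incident for at least one $s\in[1,1.1]$. Then $J$ is incident. By Step~2 there are fewer than $2^N$ such sets. It is therefore enough to show that the set of $s$ for which $J\cup\{m\}$ is incident but violates \eqref{E:goal} has measure less than $2^{-N}/10$. Below, $C$ denotes constants depending only on $n$ and $c_k$.

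Let $A'=(A_{ij})_{i,j\in J}$; its entries lie in $[-1,1]$. The vector $g=(A_{jm})_{j\in J}$ equals $s\kappa-s^{-1}\beta$, where
\[
\kappa_j=\frac R{2r_j}\in(0,\tfrac12],\qquad\beta_j=\frac{|pp_j|^2-r_j^2}{2r_jR}\in[0,2].
\]
Let $h(s)$ be the minimum of $\mu^TA\mu$ over all $\mu\in\RR^{J\cup\{m\}}$ with sum zero and $\mu_m=-1$. By \eqref{E:goal} for $J$, it is attained at a vector $\mu_*$ with $|\mu_*|\leq C$. Likewise, $\nu^TA'\nu$ attains its minimum on $\{\nu\in\RR^J\mid\sum\nu_j=1\}$ at a vector $\nu_0$ with $|\nu_0|\leq C$. Writing $\mu|_J=\nu_0+\zeta$, we find
\[
h(s)=1+\nu_0^TA'\nu_0-2\nu_0\cdot g-Q(g),\qquad\text{where}\quad Q(g)=\max_{\sum\zeta_j=0}(2\zeta\cdot g-\zeta^TA'\zeta).
\]
Here $Q$ is a quadratic form with $|\Pi g|^2/k\leq Q(g)\leq|\Pi g|^2/c_k$, where $\Pi$ is the orthogonal projection to the vectors with sum zero. Thus $s^2h(s)$ is a polynomial of degree at most four. Its coefficients of $s^4$, $s^3$ and $s^2$ are
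\[
h_4=-Q(\kappa),\qquad h_3=-2\nu_0\cdot\kappa,\qquad h_2=1+\nu_0^TA'\nu_0+2Q(\kappa,\beta),
\]
where $Q(\cdot,\cdot)$ is the associated bilinear form.

These coefficients cannot all be small. Since the entries of $\nu_0$ add up to $1$, we have
\[
|\kappa|\leq C(|h_4|^{1/2}+|h_3|).
\]
By the assumption on $J$, there is a point $x$ where the $w_j$, $j\in J$, take a common value in $[-R,0)$. By \eqref{E:gram}, the entries of $A'$ differ from $\langle Dw_i,Dw_j\rangle_x$ by at most $4|\kappa|$. Proposition~\ref{P:criterion}(1) now gives
\[
h_2\geq1-C|\kappa|-C\omega(\delta_1).
\]
Provided that $C\omega(\delta_1)\leq1/2$, one of $|h_2|,|h_3|,|h_4|$ is therefore at least $1/C$, for a larger $C$.

A subset of $[1,1.1]$ of measure $\ell>0$ contains five points with mutual distances at least $\ell/5$. By Lagrange interpolation at such points, the set $\{|h|\leq\theta\}$ has measure at most $C\theta^{1/4}$. Fix $\theta=\theta(n,c_k)>0$ making this less than $2^{-N}/10$.

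Suppose that $|h(s)|>\theta$ and that $J\cup\{m\}$ is incident. By \eqref{E:sumzero} and Proposition~\ref{P:criterion}(1), $h(s)\geq-C\omega(\delta_1)$. Provided that $C\omega(\delta_1)<\theta$, we conclude that $h(s)>\theta$. Every $\mu$ with sum zero can be written as $a\mu_*+\zeta$, with $\zeta$ supported on $J$ and of sum zero. The minimality of $\mu_*$ gives
\[
\mu^TA\mu=a^2h(s)+\zeta^TA'\zeta\geq\theta a^2+c_k|\zeta|^2\geq c_{k+1}|\mu|^2
\]
for a constant $c_{k+1}>0$ depending only on $n$ and $c_k$. This determines $c_3,\dots,c_N$. Finally we choose $\delta_1$ so that the finitely many provisos above hold.
\end{proof}

\section{Construction of the triangulation}\label{S:triang}

\subsection{Successive covers}
Fix $C=C(n)$ large compared with $(n+1)N$ and $1/c$. Since the open sets $X_v$ cover $X$, there is a continuous function $\delta\colon X\to(0,\delta_1]$ such that Proposition~\ref{P:criterion}(2) applies at each $x$ with the constants $C$ and $\delta(x)$. We also take $\delta$ smaller than a constant depending only on $n$, as required by the estimates below.

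Apply Proposition~\ref{P:cover} $n+1$ times, obtaining covers of \emph{levels} $1,\dots,n+1$. Each time choose $\rho$ so small that every ball $B_i$ of the new cover has the following properties.
\begin{itemize}
\item[(B1)] The center $p_i$ is a $\delta(x)$-vertex for every other $x\in B_i$.
\item[(B2)] Every member of $\EE$, and every cell of lower level, which meets $B_i$ contains $p_i$.
\item[(B3)] If a cell $P_a$ of lower level meets $B_i$, then $r_i\leq\delta(x)r_a$ for all $x\in B_i$.
\end{itemize}
This is possible by Lemma~\ref{L:vertex}, because the sets in (B2) form a locally finite closed family and $\rho$ need not be continuous. At a point $x$, formal differentials will be taken with respect to the centers, other than $x$, of all the balls containing $x$. There are at most $(n+1)N$ of these.

Let $I_s(x)$ be the set of indices of the cells of level $s$ containing $x$. Choose $b\in I_s(x)$, and let $H_s$ be the map with components $w_a-w_b$, for $a\in I_s(x)\setminus\{b\}$. It has no components if $|I_s(x)|=1$. Near $x$, each cell of level $s$ is either empty or the preimage under $H_s$ of a polyhedral cone.

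\begin{lem}\label{L:orth}
Let $x\in X$ and let $a,b\in I_s(x)$ be distinct. If $x\in B_i\setminus\{p_i\}$ for a ball of level greater than $s$, then
\[
|\langle Dw_a-Dw_b,e_i\rangle_x|\leq\delta(x).
\]
For every $x\in X$, all eigenvalues of the Gram matrix of $(H_1,\dots,H_{n+1})$ at $x$ are at least $c/2$, and $|I_s(x)|=1$ for some $s$.
\end{lem}

\begin{proof}
By the law of cosines,
\[
\langle Dw_a,e_i\rangle_x=\frac{w_a(x)-w_a(p_i)}{|xp_i|}+\frac{|xp_i|}{2r_a}.
\]
By (B2), $p_i\in P_a\cap P_b$. So $w_a=w_b$ at both $x$ and $p_i$, and the first term is the same for $a$ and $b$. The second lies in $[0,\delta(x)]$ by (B3). This proves the inequality. Hence the off-diagonal blocks of the Gram matrix have entries at most $2\delta(x)$ in absolute value. The diagonal blocks have eigenvalues at least $c$, by Proposition~\ref{P:cover}(3). The eigenvalue bound follows as $\delta$ is small. Proposition~\ref{P:criterion}(2) then gives $\sum_{s=1}^{n+1}(|I_s(x)|-1)\leq n$.
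\end{proof}

\subsection{The cells are cones}

\begin{prop}\label{P:cell}
Let $P=P_i$ be a cell of level $m$, marked by the members of $\EE$ and by the cells of level less than $m$. Then $P$ is a cone over $\partial P$ with vertex $p_i$.
\end{prop}

\begin{proof}
Let $J$ be the finite set of indices of the other cells of level $m$ which meet $P$. For $j\in J$, the function $t_j=w_j-w_i$ is non-negative on $P$ and vanishes there exactly on $P\cap P_j$. By Proposition~\ref{P:cover}(1), (2) and compactness, there is $\eta>0$ such that each $x\in P$ with $t_j(x)\leq\eta$ satisfies
\begin{equation}\label{E:near}
x\in B_j\setminus\{p_i,p_j\},\qquad\langle e_i,Dw_i-Dw_j\rangle_x\geq1/3.
\end{equation}
Let $\phi\colon\RR\to\RR$ be smooth and non-decreasing, with $\phi(t)=t/\eta$ for $t\leq\eta/2$ and $\phi(t)=1$ for $t\geq\eta$. Define
\[
\psi=\Big(1-\frac{d_{p_i}^2}{r_i^2}\Big)\prod_{j\in J}\phi(t_j).
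\]
On $P$ this function takes values in $[0,1]$, with $\psi^{-1}(0)=\partial P$ and $\psi^{-1}(1)=\{p_i\}$. We show that the proper map $\psi\colon P\setminus\{p_i\}\to[0,1)$ is a submersion at each point $x$. Put $H=(H_1,\dots,H_{m-1})$.

Suppose first that $x\notin\partial P$, so that $P$ contains a neighborhood of $x$. Then $-D\log\psi$ is a positive multiple of a convex combination $\Lambda$ of $e_i$ and of the vectors $Dw_i-Dw_j$ with $t_j(x)\leq\eta$. We have $|\Lambda|\leq2$, and $\langle\Lambda,e_i\rangle_x\geq1/3$ by \eqref{E:near}. So $\langle\Lambda,\Lambda\rangle_x\geq1/10$ by Proposition~\ref{P:criterion}(1). By Lemma~\ref{L:orth}, the product of $\Lambda$ with the formal differential of any component of $H$ is at most $2\delta(x)$ in absolute value. Proposition~\ref{P:criterion}(2), applied to $H$ and a multiple of $\log\psi$, shows that $(H,\psi)$ is a submersion at $x$ for the marking by $\EE$. Take a product chart $O'\times O''\times Z$, with $H$ and $\psi$ as the first two projections. The cells of lower level are pulled back from subpolyhedra of $O'$. Therefore $O'\times Z$ is an MCS space for the enlarged marking, and $\psi$ is a submersion at $x$.

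Suppose now that $x\in\partial P$, and put $J_0=I_m(x)\setminus\{i\}$. Near $x$ we have $\psi=u\prod_{j\in J_0}t_j$, with $u$ positive and Lipschitz. For one index $j_0\in J_0$ put $t'_{j_0}=t_{j_0}u/u(x)$, and put $t'_j=t_j$ for the others. The difference $t'_{j_0}-t_{j_0}$ is a product of two Lipschitz functions vanishing at $x$, so $Dt_{j_0}$ is also a formal differential of $t'_{j_0}$. By Lemma~\ref{L:orth} and Proposition~\ref{P:criterion}(2), $(H,(t'_j)_{j\in J_0})$ is a submersion at $x$. In a product chart, $P$ is given by the inequalities $t'_j\geq0$, and $\psi=u(x)\prod t'_j$. The map
\[
[0,\infty)^{J_0}\to[0,\infty)\times\RR^{J_0\setminus\{j_0\}},\qquad t'\mapsto\Big(\prod_jt'_j,\ (t'_j-t'_{j_0})_{j\neq j_0}\Big)
\]
is a homeomorphism, since the product increases from $0$ to $\infty$ along each maximal ray parallel to the diagonal. Treating the cells of lower level as before, we see that $\psi|_P$ is a submersion at $x$.

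By Theorem~\ref{T:Sieb}, $P\setminus\{p_i\}\cong\partial P\times[0,1)$ as marked spaces. Passing to one-point compactifications gives the cone structure. By (B2), each non-empty mark contains the vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Define closed sets $X=Z_0\supset Z_1\supset\dots\supset Z_{n+1}$ by
\[
Z_m=\{x\in X\mid|I_s(x)|\geq2\text{ for all }s\leq m\}.
\]
We prove, by downward induction on $m$, that $Z_m$ has a locally finite triangulation in which its intersections with the members of $\EE$ and with the cells of level at most $m$ are subcomplexes. By Lemma~\ref{L:orth}, $Z_{n+1}$ is empty.

Assume that $Z_m$ is triangulated, and let $P$ be a cell of level $m$. The set $Z_{m-1}$ is a union of intersections of cells of level less than $m$. By Proposition~\ref{P:cell}, $Z_{m-1}\cap P$ is therefore either empty or the subcone over
\[
Z_{m-1}\cap\partial P=Z_m\cap P.
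\]
This base is a finite subcomplex of $Z_m$, possibly empty. Triangulate each non-empty $Z_{m-1}\cap P$ as the simplicial cone over its base, with the center of $P$ as a new vertex. These compact sets form a locally finite cover of $Z_{m-1}$, and two of them meet only in a subcomplex of $Z_m$. Together they give a locally finite triangulation of $Z_{m-1}$. If $M$ is a member of $\EE$ or a cell of level less than $m$, then $M\cap Z_{m-1}\cap P$ is empty or the subcone over the subcomplex $M\cap Z_m\cap P$. This completes the induction.

For $m=0$ we obtain a triangulation of $X$ in which the members of $\EE$, and hence all extremal subsets, are subcomplexes.
\end{proof}

\section{Group actions and topological recognition in dimension four}\label{S:four}

\subsection{Equivariant triangulations}

\begin{proof}[Proof of Theorem~\ref{T:group}]
Let $\pi\colon X\to X/G$ be the projection. The orbit space is a compact Alexandrov space \cite[4.6]{BGP}. For each closed subgroup $H$, the image $\pi(X^H)$ of its fixed point set is extremal \cite[Section~4]{PP}. Triangulate $X/G$ by Theorem~\ref{T:main}. If $\pi(x)$ and $\pi(y)$ lie in the same open simplex, they lie in the same sets $\pi(X^H)$. Each of the compact Lie groups $G_x$ and $G_y$ is then conjugate to a subgroup of the other, so they are conjugate.

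Let $G$ be finite and let $\Delta$ be a closed simplex. Since the orbit type is constant over its interior, $\pi$ restricts there to a covering, which is trivial. Each section extends continuously to $\Delta$. Indeed, a small convex neighborhood of $y\in\Delta$ meets the interior in a connected set, whose lift lies near a single point of the finite set $\pi^{-1}(y)$. The restriction of a lift of $\Delta$ to a face is a lift of that face. The lifted simplices thus form a regular cell structure on $X$, and $G$ permutes them preserving barycentric coordinates. Its barycentric subdivision is the required triangulation.
\end{proof}

\subsection{Alexandrov $4$-spaces}
We use two results from low-dimensional topology. First, a PL action of a finite group on a PL $4$-manifold is smooth for some smooth structure (Lange \cite{La}). Second, a closed connected smooth $3$-manifold with finite fundamental group has a metric of constant curvature $1$ (Perelman; see \cite{MT}). This metric can be chosen invariant under any given smooth action of a finite group (Dinkelbach and Leeb \cite{DL}).

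\begin{proof}[Proof of Theorem~\ref{T:orbifold}]
If $X$ has boundary, pass to its double, which is a closed Alexandrov space \cite{P1}. If the resulting space is not orientable, pass to its ramified orientable double cover \cite[Theorem~A]{HS}. Isometries lift under both constructions. So $X$ is the quotient of a closed orientable Alexandrov $4$-space by a normal subgroup of a finite group of isometries, with quotient group $G$. The quotient of a Riemannian orbifold by a finite group of isometries is a Riemannian orbifold. We may therefore assume that $X$ is closed and orientable.

Every space of directions of $X$ is then homeomorphic to a spherical $3$-manifold (see \cite[Corollary~2.3]{GG} and \cite[Section~2]{CNZ}). By the conical neighborhood theorem, the non-manifold points of $X$ are isolated. Take an equivariant triangulation as in Theorem~\ref{T:group}. The local topology is constant along open simplices, so the non-manifold points are vertices.

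Let $L$ be the link of a vertex $x$. Since $L\times\RR$ is a $4$-manifold, $L$ is a polyhedral homology $3$-manifold, and hence a closed PL $3$-manifold. The open cones over $L$ and over $\Sigma_x$ both give neighborhood bases at $x$. Nesting their punctured versions shows that $L$ and $\Sigma_x$ are homotopy equivalent. Thus $L$ is connected and has finite fundamental group.

Remove the open stars of the original vertices in the second barycentric subdivision. What remains is a compact PL $4$-manifold $M$ with a PL action of $G$. Its boundary components are copies of the links, and $X$ is recovered equivariantly by attaching a cone to each of them. Apply Lange's theorem to the action of $G\times\mathbb{Z}_2$ on the double of $M$. The fixed point set $\partial M$ of the reflection becomes a smooth hypersurface, so $M$ becomes a smooth $G$-manifold with boundary.

In each $G$-orbit of boundary components, give one component a metric of curvature $1$ invariant under its stabilizer, and transport this metric to the others. Each component is now a space form $S^3/\Gamma$, and the cone over it is the orbifold $D^4/\Gamma$. Attaching these cones along an equivariant collar of $\partial M$ gives a smooth orbifold with a smooth $G$-action, equivariantly homeomorphic to $X$. Averaging any Riemannian metric on it makes the action isometric.
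\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:smooth}]
Let a finite group $G$, possibly trivial, act isometrically on an Alexandrov space which is a closed topological $4$-manifold. Take an equivariant triangulation. As above, the links of the vertices are closed PL $3$-manifolds. They are simply connected, because the vertices are manifold points. By the Poincar\'e conjecture they are PL spheres, so the triangulation is a PL structure. Lange's theorem gives an invariant smooth structure. Conversely, a smooth action preserves a Riemannian metric, and a closed Riemannian manifold is an Alexandrov space.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} M. Alattar and L. Tadman, \emph{Regularity of resolutions and limits of manifolds with a uniform contractibility function}, arXiv:2507.17557.

\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A course in metric geometry}, Grad. Stud. Math. 33, Amer. Math. Soc., 2001.

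\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992), no.~2, 1--58.

\bibitem{CDEFT} S.-W. Cheng, T. K. Dey, H. Edelsbrunner, M. A. Facello and S.-H. Teng, \emph{Sliver exudation}, J. ACM 47 (2000), 883--904.

\bibitem{CNZ} D. Corro, J. N\'u\~nez-Zimbr\'on and M. Zarei, \emph{Torus actions on Alexandrov $4$-spaces}, arXiv:1902.09402.

\bibitem{DL} J. Dinkelbach and B. Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric $3$-manifolds}, Geom. Topol. 13 (2009), 1129--1173.

\bibitem{DH} E. Dyer and M.-E. Hamstrom, \emph{Completely regular mappings}, Fund. Math. 45 (1958), 103--118.

\bibitem{Fr} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{F1} T. Fujioka, \emph{A fibration theorem for collapsing sequences of Alexandrov spaces}, arXiv:1905.05484.

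\bibitem{F2} T. Fujioka, \emph{Alexandrov spaces are CS sets}, arXiv:2404.14587.

\bibitem{Ga} F. Galaz-Garc\'ia, \emph{Simply connected Alexandrov $4$-manifolds with positive or nonnegative curvature and torus actions}, arXiv:1208.3041.

\bibitem{GG} F. Galaz-Garc\'ia and L. Guijarro, \emph{On three-dimensional Alexandrov spaces}, Int. Math. Res. Not. (2015), no.~14, 5560--5576.

\bibitem{GQ} J. Ge and C. Qian, \emph{Collapse to nonsmoothable manifolds under lower sectional and positive Ricci curvature bounds}, arXiv:2610.05117.

\bibitem{HS} J. Harvey and C. Searle, \emph{Orientation and symmetries of Alexandrov spaces with applications in positive curvature}, J. Geom. Anal. 27 (2017), 1636--1666.

\bibitem{Il} S. Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983), 487--501.

\bibitem{K1} V. Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. 12 (2002), 121--137.

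\bibitem{K2} V. Kapovitch, \emph{Perelman's stability theorem}, Surv. Differ. Geom. 11, Int. Press, 2007, 103--136.

\bibitem{La} C. Lange, \emph{Equivariant smoothing of piecewise linear manifolds}, arXiv:1507.02395.

\bibitem{Ma} C. Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016), 147--176.

\bibitem{Mi} E. Michael, \emph{Continuous selections. II}, Ann. of Math. (2) 64 (1956), 562--580.

\bibitem{MY} A. Mitsuishi and T. Yamaguchi, \emph{Good coverings of Alexandrov spaces}, Trans. Amer. Math. Soc. 372 (2019), 8107--8130.

\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. 3, Amer. Math. Soc., 2007.

\bibitem{P1} G. Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem{P2} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, Algebra i Analiz 5 (1993), no.~1, 232--241.

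\bibitem{PP} G. Perelman and A. Petrunin, \emph{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, Algebra i Analiz 5 (1993), no.~1, 242--256.

\bibitem{Pet} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. 11, Int. Press, 2007, 137--201.

\bibitem{PW} C. Pro and F. Wilhelm, \emph{Stability, finiteness and dimension four}, arXiv:2006.02450.

\bibitem{Si} L. C. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972), 123--163.

\end{thebibliography}

\end{document}
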